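\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title[Prevalent periodicity in ergodic optimisation]{Prevalent periodicity in ergodic optimisation without uniform hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Hunt and Ott conjectured that in a chaotic dynamical system the largest ergodic average of almost every smooth function is attained on a periodic orbit. We prove that for every smooth diffeomorphism of a closed manifold of dimension at most three, every smooth flow in dimension at most four, and every $1\le r\le\infty$, the maximising measure of a prevalent $C^r$ function is either periodic or non-hyperbolic. For $r\le2$ this holds in every dimension. In particular periodic optimisation is prevalent for all Axiom A diffeomorphisms and flows in these ranges, and for the Lorenz attractor.
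\end{abstract}
\maketitle

Ergodic optimisation studies the invariant measures of a dynamical system which give the greatest possible integral to a prescribed function $f$, the \emph{maximising measures} of $f$. Its central problem comes from numerical experiments of B.R. Hunt and E. Ott \cite{HuOt96}, later extended to flows in \cite{YaHuOt00}. These suggested that if the system is chaotic then for almost every smooth $f$ the maximum is attained on a periodic orbit. Surveys of the subject may be found in \cite{Bo18,Je19}.

The topological form of this conjecture, proposed by G. Yuan and Hunt \cite{YuHu99}, is well understood when the system is uniformly hyperbolic and $f$ has low regularity. G. Contreras \cite{Co16} proved it for Lipschitz functions over expanding maps, and W. Huang, Z. Lian, X. Ma, L. Xu and Y. Zhang \cite{HLMXZa,HLMXZb} for H\"older and $C^1$ functions over Axiom A diffeomorphisms and flows. The perturbations used in these works are not small in $C^2$.

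The measure-theoretic form is usually phrased in terms of prevalence \cite{HuSaYo92}. A Borel subset of a Fr\'echet space is \emph{shy} if some compactly supported probability measure vanishes on all of its translates, and a set is \emph{prevalent} if its complement lies in a shy set. Countable unions of shy sets are shy, and shy sets have empty interior. I.D. Morris \cite{Mo21} showed that uniqueness of the maximising measure is prevalent for arbitrary dynamics, and asked for prevalent versions of the results of \cite{Co16,HLMXZa,HLMXZb} and of the zero entropy theorem of \cite{Mo08}. Following \cite{BoZh16,DiLiZh24}, Z. Hao, I. Koval and Z. Li \cite{HaKoLi26} have established prevalent periodicity for Lipschitz functions on subshifts of finite type. R. Gao, W. Shen and R. Zhang \cite{GaShZh25} have shown that periodicity is typical, in both senses, for smooth functions over real-analytic expanding maps of the circle.

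All of these periodicity theorems assume uniform hyperbolicity, a property which the H\'enon map and the Lorenz flow do not have. In symbolic dynamics it is known that typical periodicity extends to some further systems \cite{HuJeXuZh26a} and fails for others \cite{HuJeXuZh26b}. In this article we show that for smooth systems the only hyperbolicity required is that of the maximising measure itself.

Let $M$ be a closed Riemannian manifold carrying a $C^\infty$ diffeomorphism or flow. A compact invariant set $X\subseteq M$ is \emph{isolated} if it contains every orbit which remains in some fixed neighbourhood of $X$. Examples are $M$ itself and any attractor. We fix a nonempty isolated set $X$, write $\nu(f):=\int f\,d\nu$, and let $\beta(f)$ be the maximum of $\nu(f)$ over the invariant probability measures on $X$. An ergodic measure is \emph{periodic} if it is supported on a periodic orbit or an equilibrium. It is \emph{hyperbolic} if all of its Lyapunov exponents are nonzero, except for that of the flow direction.

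\begin{theorem}\label{th:main}
Let $X$ be an isolated set of a $C^\infty$ diffeomorphism or flow on $M$, and let $r\in\{1,2,\ldots,\infty\}$. Every $f$ in a prevalent and residual subset of $C^r(M)$ has a unique maximising measure $\mu$, and at least one of the following holds:
\begin{enumerate}[(i)]
\item $\mu$ is periodic;
\item $\mu$ is not hyperbolic;
\item $r\ge3$, and $\mu$ has at least two positive and at least two negative Lyapunov exponents, counted with multiplicity.
\end{enumerate}
\end{theorem}

Irrational rotations show that (ii) cannot be omitted. We do not know whether (iii) is needed. It cannot occur in low dimensions, and we obtain:

\begin{corollary}\label{co:main}
Let $X$ and $r$ be as above.
\begin{enumerate}[(a)]
\item Suppose that every non-periodic ergodic measure on $X$ is hyperbolic. If $r\le2$, or $\dim M\le3$, or the system is a flow and $\dim M\le4$, then the maximising measure of a prevalent $f\in C^r(M)$ is periodic.
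\item For every surface diffeomorphism and every three-dimensional flow, the maximising measure of a prevalent $f\in C^r(M)$ has zero entropy.
\end{enumerate}
\end{corollary}

Part (b) holds because in these dimensions a non-hyperbolic ergodic measure has zero entropy, by Ruelle's inequality in both directions of time. The hypothesis of (a) is satisfied by Axiom A systems. It is also satisfied by three-dimensional singular hyperbolic attractors \cite{MoPaPu04}, and hence by the attractor of the classical Lorenz equations \cite{Tu02}.

The proof has three steps. We first sharpen the convexity argument of \cite{Mo21} to obtain some inequalities which hold for prevalent $f$. We then show that under these inequalities a hyperbolic maximising measure has a \emph{uniformly} hyperbolic support of very low complexity. Finally we show that if this support is not a periodic orbit then it splits into cyclically permuted pieces at every scale, and we obtain a contradiction by comparing the closest encounters between the pieces at two different scales.

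Diffeomorphisms will be treated by suspension, so we consider a flow $(\varphi_t)$ with vector field $V$. The letters $C$ and $c$ denote positive constants which may change from line to line. A \emph{closed orbit} $\gamma$ is a non-constant periodic orbit, possibly traversed several times. We write $|\gamma|$ for its duration, $\gamma(g)$ for the integral of $g$ along it with respect to time, and $\nu_\gamma:=\gamma/|\gamma|$.

There are only countably many isolated sets, since each is the maximal invariant subset of a finite union of sets from a countable base. Enumerate those which are uniformly hyperbolic and have no equilibria, and list the closed orbits of each in order of duration. For a hyperbolic closed orbit $\gamma$ let $\varpi(\gamma)>0$ be the sum of $2^{-i}j^{-2}$ over all $(i,j)$ such that $\gamma$ is the $j$th orbit of the $i$th set. Let $\mathcal L$ be the family of signed measures
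\[\nu_\gamma\qquad\text{and}\qquad\frac{\gamma_1+\gamma_2-\gamma_3-\gamma_4}{|\gamma_1|+|\gamma_2|+|\gamma_3|+|\gamma_4|}\]
formed from hyperbolic closed orbits. We give these the weights $\varpi(L):=\varpi(\gamma)$ and $\varpi(L):=\prod_i\varpi(\gamma_i)$ respectively.

Fix an integer $s\ge1$. Let $\mathcal H$ be the following family of smooth functions of $C^s$ norm at most one. It contains the Laplace eigenfunctions $e_1,e_2,\ldots$, normalised in $C^s$, with weights $\varpi(e_j):=j^{-2}$. For each hyperbolic closed orbit $\gamma$ and each $k\ge1$ it also contains a function $\psi_{\gamma,k}\ge0$, with weight $\varpi(\gamma)k^{-2}$, which vanishes on $\gamma$ and is at least $c2^{-ks}$ outside the $2^{-k}$-neighbourhood of $\gamma$. The weights are summable in both families. By Weyl's law and the Sobolev embedding theorem there is $s'$ such that every $g\in C^{s'}(M)$ has an expansion
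\begin{equation}\label{eq:expand}
g=\sum_jc_je_j,\qquad\sum_jj^4|c_j|\le C\|g\|_{C^{s'}}.
\end{equation}

We call $f\in C^1(M)$ \emph{$s$-typical} if it has a unique maximising measure $\mu$ and the following hold, with constants depending on $f$.
\begin{enumerate}
\item[(T1)] $|\nu(g)-\mu(g)|\le C\Lip(g)(\beta(f)-\nu(f))^c$ for all Lipschitz $g$ and all invariant probability measures $\nu$ on $X$.
\item[(T2)] For each $\varepsilon>0$ there is $c>0$ such that for all $L\in\mathcal L$ and $h\in\mathcal H$,
\[|L(f-\beta(f))|\ge c\,\varpi(L)\varpi(h)^2|L(h-\mu(h))|^{1+\varepsilon}.\]
\item[(T3)] If $\mu=\nu_\gamma$ for a hyperbolic closed orbit $\gamma$, then $\mu$ is the unique maximising measure of every function sufficiently $C^1$-close to $f$.
\end{enumerate}
By \eqref{eq:expand}, condition (T2) implies that for all smooth $g\ne0$,
\begin{equation}\label{eq:T2}
|L(f-\beta(f))|\ge c\,\varpi(L)\bigl(|L(g-\mu(g))|/\|g\|_{C^{s'}}\bigr)^{1+\varepsilon}.
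\end{equation}

\begin{proposition}\label{pr:typical}
Let $(\omega_h)_{h\in\mathcal H}$ be independent and uniformly distributed in $[0,1]$. For every $f_0\in C^1(M)$ the function $f:=f_0+\sum_h\omega_h\varpi(h)h$ is almost surely $s$-typical.
\end{proposition}

\begin{proof}
As a function of a single coefficient $\omega_h$, the quantity $\beta(f)$ is convex with Lipschitz constant $\varpi(h)$. As shown in \cite{Mo21}, it is differentiable almost everywhere, and its derivative equals $\varpi(h)\mu(h)$ for every maximising measure $\mu$.

Put $g_j:=j^{-2}e_j$ and $\Delta_j(\tau):=\beta(f+\tau g_j)+\beta(f-\tau g_j)-2\beta(f)\ge0$. Integration in the coefficient of $e_j$ gives $\mathbb E\Delta_j(\tau)\le2j^{-2}\tau^2$. Hence $\sum_{j,k\ge1}2^{3k/2}\Delta_j(2^{-k})$ is almost surely finite. If $\mu$ is maximising and $\delta:=\beta(f)-\nu(f)$, then for $\tau=2^{-k}$,
\[\tau|\nu(g_j)-\mu(g_j)|\le\delta+\Delta_j(\tau)\le\delta+C\tau^{3/2}.\]
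Optimising in $k$ and using \eqref{eq:expand} gives $|\nu(g)-\mu(g)|\le C\|g\|_{C^{s'}}\delta^{1/3}$. This proves uniqueness, and (T1) follows by mollifying $g$.

As a function of $\omega_h$, the quantity $D:=L(f-\beta(f))$ is convex or concave, with derivative $\varpi(h)L(h-\mu(h))$ almost everywhere. The set where this derivative has modulus at least $\varpi(h)2^{-k}$ consists of at most two intervals. The event
\[|L(h-\mu(h))|\ge2^{-k},\qquad|D|\le c\,\varpi(L)\varpi(h)^22^{-k(1+\varepsilon)}\]
therefore has probability at most $4c\,\varpi(L)\varpi(h)2^{-k\varepsilon}$. We always have $|L(h-\mu(h))|\le2$, so summing over $L$, $h$ and $k\ge0$ and letting $c\to0$ proves (T2).

For (T3) we use a locking argument of the kind introduced in \cite{YuHu99}. Fix a hyperbolic closed orbit $\gamma\subseteq X$ and a large $k$, and put $\psi:=\psi_{\gamma,k}$. An orbit arc which stays within $2^{1-k}$ of $\gamma$ follows $\gamma$ exponentially closely, so the integral of $g-\nu_\gamma(g)$ along it is $O(\|g\|_{C^1})$. Each passage from distance $2^{1-k}$ to distance $2^{-k}$ takes a definite time. The ergodic theorem therefore gives $|\nu(g)-\nu_\gamma(g)|\le C\|g\|_{C^1}\nu(\psi)$ for every invariant $\nu$.

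The values of $\omega_\psi$ for which $\nu_\gamma$ is maximising form an interval. Almost surely, then, if $\nu_\gamma$ maximises $f$ it also maximises $f+t\psi$ for some $t>0$. In that case $t\nu(\psi)\le\beta(f)-\nu(f)$ for all $\nu$, and (T3) follows.
\end{proof}

We next recall some Pesin theory \cite{BaPe07}. Fix a rational $\chi>0$ and an integer $i\ge0$. Let $\kappa(x)\in[1,\infty]$ be the least $k$ for which there is an invariant splitting $E^s\oplus\mathbb RV\oplus E^u$ along the orbit of $x$, with $\dim E^u=i$, having the following property. For all $t\in\mathbb R$ and $\tau\ge0$, the norms of the three projections at $\varphi_tx$ and the numbers
\[|V(\varphi_tx)|^{-1},\qquad e^{\chi\tau}\|D\varphi_\tau|_{E^s(\varphi_tx)}\|,\qquad e^{\chi\tau}\|D\varphi_{-\tau}|_{E^u(\varphi_tx)}\|\]
are at most $ke^{\chi|t|/100}$. Thus $\kappa(\varphi_tx)\le e^{\chi|t|/100}\kappa(x)$. The countably many sets $P=\{\kappa\le k\}$, $k\in\mathbb N$, will be called \emph{Pesin sets}. They are compact, and the splitting is continuous on each. A hyperbolic measure which is not carried by an equilibrium gives mass arbitrarily close to one to some Pesin set. Conversely, an ergodic measure which charges $P$ is hyperbolic with $i$ positive exponents.

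Fix $\tau_0\in(0,\frac14)$ such that $d(\varphi_\tau x,x)\ge\frac12|\tau||V(x)|$ for all $x$ and all $|\tau|\le2\tau_0$. The next lemma is a version of Katok's closing lemma \cite{Ka80}. We include a proof because we need a Lipschitz estimate in the presence of equilibria.

\begin{lemma}\label{le:pesin}
For each Pesin set $P$ there are $\eta>0$ and $t_0\ge2$ with the following properties.
\begin{enumerate}[(a)]
\item Let $\Gamma$ be a \emph{loop}, meaning a finite cyclic sequence of orbit arcs, each having duration at least $t_0$ and both ends in $P$. Suppose that the \emph{jumps} $\delta_i$, the distances from the end of one arc to the start of the next, are at most $\eta$. Then there is a closed orbit $\gamma$ within $C\max\delta_i$ of $\Gamma$ such that
\[|\gamma(g)-\Gamma(g)|\le C(|g|_\infty+\Lip g)\sum\delta_i\]
for all Lipschitz $g$, where $\Gamma(g)$ is the integral of $g$ along the arcs.
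\item Suppose that $\kappa(x)<\infty$, and that $y\in M$ and times $\sigma_j$ satisfy $|\sigma_{j+1}-\sigma_j-1|\le\tau_0$ and $d(\varphi_{\sigma_j}y,\varphi_jx)\le\eta\kappa(\varphi_jx)^{-10}$ for $|j|\le n$. Then $d(\varphi_\sigma y,x)\le Ce^{-\chi n/2}$ for some $\sigma$ with $|\sigma-\sigma_0|\le\tau_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E:=E^s\oplus E^u$. The map $(v,\tau)\mapsto\varphi_\tau(\exp_xv)$ on $E(x)\times\mathbb R$ has bounded second derivatives near $0$, and the inverse of its derivative at $0$ has norm $O(\kappa^2)$. It is therefore injective on a ball of radius $c\kappa^{-2}$. Its inverse is defined within distance $c\kappa^{-4}$ of $x$ and has first and second derivatives $O(\kappa^2)$ and $O(\kappa^6)$. For $1\le h\le2$ the Poincar\'e map from $\exp E(x)$ to $\exp E(\varphi_hx)$ consequently has the form $v\mapsto D\varphi_hv+R(v)$, with $R(0)=0$ and $\|DR(v)\|\le C\kappa^6|v|$. Since $E$ is invariant, the transit time is $h+O(\kappa^6|v|^2)$.

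For (a), divide the arcs into steps of duration between $1$ and $2$, with initial points $x_j$ indexed periodically. Let $m_j$ be the number of steps from $x_j$ to the nearest end of its arc, so that $\kappa_j:=\kappa(x_j)\le Ce^{\chi m_j/50}$. Write the Poincar\'e map from $\exp E(x_j)$ to $\exp E(x_{j+1})$ as $A_j+R_j$. Here $A_j=D\varphi_h$, except that at a jump we compose with the projections of the old $E^s$ and $E^u$ onto the new ones. At a jump of size $\delta$ we have $|R_j(0)|\le C\delta$, and by continuity of the splitting on $P$ the Lipschitz constant of $R_j$ near $0$ tends to zero with $\eta$.

If $t_0$ is large then the equation $v_{j+1}=A_jv_j+\xi_{j+1}$, with $\xi$ periodic, has a unique periodic solution, and
\[|v_j|\le C\sum_{l\in\mathbb Z}\kappa_l^2e^{-3\chi|j-l|/4}|\xi_l|.\]
Consider the set of periodic sequences with $|v_j|\le C_0e^{-\chi m_j/2}\max\delta_i$. On this set the numbers $\kappa_{j+1}^2\Lip R_j$ tend to zero uniformly with $\eta$. For $C_0$ large and $\eta$ small, the substitution $\xi_{j+1}=R_j(v_j)$ thus defines a contraction of the set in the corresponding weighted supremum norm. Its fixed point gives a closed orbit with $\sum|v_j|\le C\sum\delta_i$. The errors in the transit times obey the same bound, and (a) follows.

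For (b), slide $\varphi_{\sigma_j}y$ along the flow to a point $\exp v_j$ with $v_j\in E(\varphi_jx)$ and $|v_j|\le C\eta\kappa(\varphi_jx)^{-8}$. The Poincar\'e image of $\exp v_j$ and the point $\exp v_{j+1}$ lie on one orbit at most $2\tau_0$ apart in time. By the choice of $\tau_0$ and the injectivity above, they coincide. Variation of constants gives
\[|v_j|\le e^{-\chi(n-|j|)}+C\eta\sum_{|l|\le n}e^{-\chi|j-l|}|v_l|.\]
For small $\eta$ this implies $\max_j|v_j|e^{\chi(n-|j|)/2}\le2$.
\end{proof}

The second step of the argument is valid in every dimension.

\begin{theorem}\label{th:uniform}
Let $f$ be $s$-typical, and suppose that its maximising measure $\mu$ is hyperbolic and not periodic. Then the support $K$ of $\mu$ is a uniformly hyperbolic set without equilibria. Moreover, for arbitrarily large $n$ it lies within $e^{-n}$ of an orbit arc of duration at most $Cn$.
\end{theorem}

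\begin{proof}
Choose a Pesin set $P$ with $\mu(P)>\frac12$. By the theorems of Egorov and Fubini there is a compact set $B\subseteq K\cap P$, lying in a small transversal disc and having positive transverse measure, on which the ergodic averages of $1_P$ converge uniformly. Since $\mu$ is not periodic we may shrink $B$ so that its return time $\rho$ is at least $t_0$. The return map is ergodic and $\rho$ is integrable. For fixed $A,\delta>0$ and large $n$, uniform convergence shows that for all $x,y\in B$ and $t,t'\in[0,An]$,
\begin{equation}\label{eq:regular}
\kappa(\varphi_tx)\le e^{\delta n},\quad\text{and}\quad\varphi_{t+\tau}x,\ \varphi_{t'+\tau}y\in P\ \text{ for some }\tau\in[0,\delta n].
\end{equation}

We work along the orbit $z_t:=\varphi_tz$ of one point $z\in B$, chosen to satisfy the ergodic theorem for the countably many functions used below. Call $t>0$ a \emph{visit} if $z_t\in B$, and put $U_g(t):=\int_0^t(g(z_\tau)-\mu(g))\,d\tau$. By Atkinson's theorem \cite{At76} an integrable real cocycle of mean zero over an ergodic transformation is recurrent. We may thus also suppose that there are visits $t_j\to\infty$ with $z_{t_j}\to z$ and $U_f(t_j)\to0$.

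Call two times $t,t'\ge t_0$ \emph{admissible} if $z_t,z_{t'}\in P$ and either $t=t'$ or $|t-t'|\ge t_0$. Any two visits are admissible. In this proof $g$ always denotes the distance to some subset of $M$. On any orbit arc of duration at least one we then have
\begin{equation}\label{eq:sup}
\max g^2\le C\int g\,dt.
\end{equation}

\emph{We first claim} that if a loop $\Gamma$ consists of arcs of the orbit of $z$, and its jumps join admissible times and have size at most $\delta$, then
\begin{equation}\label{eq:loop}
|\Gamma(g)/\Gamma(1)-\mu(g)|\le C\delta^c.
\end{equation}
We may assume that $\delta$ is small. The closed orbits given by Lemma \ref{le:pesin}(a) then lie in $X$, so the integral of $f-\beta(f)$ along each is nonpositive. Let $t<t'$ be admissible with $d(z_t,z_{t'})\le\delta$. The loop with the single arc $[t,t']$ gives $U_f(t')-U_f(t)\le C\delta$. The loop with arcs $[0,t]$ and $[t',t_j]$ gives $U_f(t)-U_f(t')\le C\delta$ in the limit $j\to\infty$. Summing over the jumps of $\Gamma$ we get $|\Gamma(f-\beta(f))|\le C\delta\,\Gamma(1)$. The closed orbit $\gamma$ which shadows $\Gamma$ therefore has $\beta(f)-\nu_\gamma(f)\le C\delta$, and (T1) proves the claim. In particular, for admissible $t$ and $t'$,
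\begin{equation}\label{eq:U}
|U_g(t)-U_g(t')|\le C|t-t'|\,d(z_t,z_{t'})^c.
\end{equation}

\emph{Our second claim} is that there are such loops $\Gamma_n$ with jumps at most $e^{-n}$ and duration $e^{o(n)}$. The proof is an entropy version of a counting argument of Bressaud and Quas \cite{BrQu07}. Following Ma\~n\'e \cite{Ma81}, divide each set $\{x\in B:\lfloor\rho(x)/\tau_0\rfloor=l\}$ into $e^{O(l)}$ pieces of diameter at most $e^{-C_0l}$, where $C_0$ is large. The resulting partition of $B$ has finite entropy. If $x,y\in B$ have the same itinerary at the returns $-n,\ldots,n-1$, then Lemma \ref{le:pesin}(b) applies, the times being synchronised at each return. Hence $d(x,y)\le Ce^{-\chi n/2}$.

Let $\xi_1,\xi_2,\ldots$ be the successive blocks of $2n$ symbols in the itinerary of a random point of $B$. If $h$ is the entropy rate of the itinerary, then the Shannon entropies satisfy $H(\xi_1)=2nh+o(n)$ and $H(\xi_1,\ldots,\xi_p)\ge2nhp$. Join one block to another by an arrow if they occur consecutively with positive probability. Each arrow is realised by an arc of the orbit of $z$ running between the centres of the two blocks. A cycle of blocks therefore gives a loop with jumps $O(e^{-\chi n/2})$. Its duration is at most $2\sum t(\xi)$, where $t(\xi)$ is the supremum of the durations compatible with the block $\xi$.

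Fix $\delta>0$ and let $p:=\lceil e^{\delta n}\rceil$. The event $\sum_{l\le p}t(\xi_l)\le Cnp$ has probability at least $\frac12$. Suppose that no cycle has $\sum t(\xi)\le Cnp$. On this event the blocks $\xi_1,\ldots,\xi_p$ then span an acyclic graph, so they are distinct and their order is determined by their set. Let $\xi^\pi$ be their rearrangement by an independent uniformly random permutation $\pi$. Then $H(\pi\mid\xi^\pi)\le\frac12\log p!$, and so
\[2nhp+\log p!\le H(\xi^\pi,\pi)\le pH(\xi_1)+\tfrac12\log p!.\]
This gives $\log p!=o(np)$, which is false. For all large $n$ there is therefore a loop with jumps $O(e^{-\chi n/2})$ and duration $O(ne^{\delta n})$, and the claim follows.

We draw two consequences. Applying \eqref{eq:loop} to $\Gamma_n$ and $\Gamma_{n+1}$ with $g=\dist(\cdot,\Gamma_n)$, and using \eqref{eq:sup}, we see that $\Gamma_{n+1}$ lies within $Ce^{-cn}$ of $\Gamma_n$. By summation the same is true of all later loops, and hence of $K$, since these loops equidistribute to $\mu$. Let $N(n)$ be the least number of cells in a Borel partition of $B$ into sets of diameter at most $e^{-n}$. The points of $B$ within $e^{-n}$ of an orbit arc of duration $\tau_0$ form a set of diameter $O(e^{-n})$, so $N(n)=e^{o(n)}$. Furthermore \eqref{eq:sup} and \eqref{eq:loop} give $\max_Kg\le Ce^{-cn}+e^{o(n)}(\mu(g)+e^{-cn})^{1/2}$ for every distance function $g$. Choosing $n$ suitably, we obtain
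\begin{equation}\label{eq:dense}
\max_Kg\le C\mu(g)^c.
\end{equation}

\emph{Our third claim} is that for some $A$ and arbitrarily large $n$ there is a visit $\sigma$ such that
\begin{equation}\label{eq:return}
d(z_t,z_{t'})\le e^{-n}\quad\text{for some }t,t'\in[\sigma,\sigma+An]\text{ with }t'-t\ge\tau_0.
\end{equation}
Suppose not. Two of the first $N(n)+1$ visits lie in the same cell, so $N(n)/n\to\infty$. Fix a large $A$, let $n$ be large in terms of $A$, and put
\[S:=An,\qquad W:=C_2N(n)^2/N(\theta n).\]
The small constant $\theta$, the large constant $C_2$ and all other constants in the proof of this claim are independent of $A$. Note that $S=o(N(\theta n))$ and $W=e^{o(n)}$. By \eqref{eq:U}, if two visits $t,t'\le2W$ lie in the same cell then
\begin{equation}\label{eq:cell}
|U_g(t)-U_g(t')|\le e^{-cn}.
\end{equation}

Call a cell \emph{heavy} if it receives at least $c_1W/N(n)$ visits before time $2W$. Call a visit $\sigma\le W$ \emph{good} if there is a visit $\sigma^+\in[\sigma+S,\sigma+S+C_1]$ to a heavy cell, and fix such a $\sigma^+$. The times which are not followed by a visit within $C_1-1$ have small density when $C_1$ is large. At most $c_1W$ visits before time $2W$ are to cells which are not heavy. For suitable $C_1$ and $c_1$ there are therefore at least $cW$ good visits.

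Fix a cell $v$, and let $E_v$ be the set of cells which contain $z_{\sigma^+}$ for some good visit $\sigma$ to $v$. Let $t,t'\le2W$ be visits to cells of $E_v$ with $t'-t\ge C_1+1$, and let $\sigma_1,\sigma_2$ be corresponding good visits to $v$. Three applications of \eqref{eq:cell} give
\[\bigl|U_g(t')-U_g(t)+U_g(\sigma_1^+)-U_g(\sigma_1)-U_g(\sigma_2^+)+U_g(\sigma_2)\bigr|\le3e^{-cn}.\]
Take for $g$ the distance to the union of the arcs $[t,t']$, $[\sigma_1,\sigma_1^+]$ and $[\sigma_2,\sigma_2^+]$. The left side is then at least $\mu(g)$. By \eqref{eq:dense} these arcs are $e^{-cn}$-dense in $K$. If $\theta$ is small it follows that $N(\theta n)\le C(t'-t+S)$, whence $t'-t\ge cN(\theta n)$.

The cells of $E_v$ thus receive at most $CW/N(\theta n)$ visits before time $2W$. Since they are heavy, there are at most $CN(n)/N(\theta n)$ of them. The number of pairs of cells arising from good visits is therefore at most $CW/C_2$, where $C$ does not depend on $C_2$. For large $C_2$ we obtain distinct good visits $\sigma_1,\sigma_2$ in one cell such that $\sigma_1^+,\sigma_2^+$ also lie in one cell. The failure of \eqref{eq:return} gives $|\sigma_1-\sigma_2|\ge4S$.

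We may assume that $\sigma_2^+-\sigma_2\le\sigma_1^+-\sigma_1$. Let $g$ now be the distance to the arc $[\sigma_1,\sigma_1^+]$. By \eqref{eq:cell} its integral over $[\sigma_2,\sigma_2^+]$ is at most $2e^{-cn}$. By \eqref{eq:sup}, for each integer $0\le j\le S$ there is $\zeta_j\in[\sigma_1,\sigma_1^+]$ with $d(z_{\zeta_j},z_{\sigma_2+j})\le e^{-cn}$. The points $z_{\zeta_j+1}$ and $z_{\zeta_{j+1}}$ are within $Ce^{-cn}$ of each other, so the failure of \eqref{eq:return} forces $|\zeta_{j+1}-\zeta_j-1|<\tau_0$.

In view of \eqref{eq:regular} we may apply Lemma \ref{le:pesin}(b) at the middle of the second arc, and then move both of the resulting points forward into $P$. This produces distinct admissible times $t,t'\le2W$ with $d(z_t,z_{t'})\le e^{-\chi S/5}$. By \eqref{eq:U} and \eqref{eq:dense} the arc between them is $e^{-cS}$-dense in $K$. We have shown that
\[N(cAn)\le CN(n)^2/N(\theta n).\]
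Put $a_j:=\log N(\theta^{-j})$. Since $A$ is arbitrary, for each $k$ we have $a_{j+k}-a_j\le a_j-a_{j-1}+C$ for all large $j$. The sequence $(a_j)$ is nondecreasing, so summing over $j\le J$ gives $(k-1)a_J\le CJ+O(1)$. But $a_J\ge J\log(1/\theta)$ for large $J$. This is a contradiction when $k$ is large, and the claim is proved.

We now finish the proof. In \eqref{eq:return} replace $t'-t$ by a bounded multiple if it is less than $t_0$, and use \eqref{eq:regular} to move both points into $P$. We obtain distinct admissible times in $[\sigma,\sigma+2An]$ at which the points are within $e^{-n/2}$ of each other. By \eqref{eq:U} and \eqref{eq:dense}, the set $K$ lies within $e^{-cn}$ of the arc $[\sigma,\sigma+2An]$. This is the second assertion of the theorem.

On this arc $\kappa=e^{o(n)}$. In particular $|V|\ge e^{-o(n)}$ there, so $K$ contains no equilibria. Let $(\Psi_t)$ be the flow induced by $D\varphi_t$ on the bundle $TM/\mathbb RV$, and let $h:=\delta n$. At points of the arc we have $\max(|\Psi_hv|,|\Psi_{-h}v|)\ge e^{\chi h/2}|v|$. Moving the base point by $e^{-cn}$ changes $\Psi_{\pm h}$ by at most $e^{Ch-cn+o(n)}$. For small $\delta$ and a suitable large $n$ it follows that $\max(|\Psi_hv|,|\Psi_{-h}v|)\ge2|v|$ throughout $K$. Thus $\Psi$ has no nonzero bounded orbit over $K$. A linear flow with this property over a compact chain recurrent base is uniformly hyperbolic \cite{Se75}, and $K$ is chain recurrent because it is the support of an invariant measure.
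\end{proof}

The third step shows that the situation described in Theorem \ref{th:uniform} does not arise.

\begin{theorem}\label{th:periodic}
Let $f$ be $s$-typical with hyperbolic maximising measure $\mu$. Suppose either that $s\le2$ and $f\in C^s(M)$, or that $f\in C^2(M)$ and $\mu$ has at most one positive or at most one negative Lyapunov exponent. Then $\mu$ is periodic.
\end{theorem}

\begin{proof}
Suppose not. By Theorem \ref{th:uniform} the support $K$ is uniformly hyperbolic. Its intersection with a small transversal disc can be covered by $O(n)$ balls of radius $O(e^{-n})$ for arbitrarily large $n$, and so is totally disconnected. The standard theory of such sets \cite{An10,Bo72} provides a finite union $\Sigma$ of disjoint transversal discs, meeting every orbit in $K$, with the following properties. The set $Y:=K\cap\Sigma$ is compact, the first return map $T$ is smooth near $Y$, and $Y$ lies in an isolated hyperbolic set $\Lambda\subseteq X\cap\Sigma$ of $T$ which we may identify with a one-step subshift of finite type having small cylinders.

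We regard $\Sigma$ as a subset of a Euclidean space, and extend $T$ and functions defined near $\Lambda$ by cutting off. Let $\lambda<1<b$ be such that points of $\Lambda$ which agree on $[-j,j]$ are within $C\lambda^j$ of each other, and points which do not are at least $cb^{-j}$ apart. We take $\lambda$ also to be a rate of hyperbolicity, and $b$ a Lipschitz constant for $T^{\pm1}$.

The measure $\mu$ induces a fully supported ergodic probability measure $\mu_Y$ on the infinite subshift $Y$. Let $R$ be the return time to $\Sigma$ and put $F(x):=\int_0^{R(x)}(f(\varphi_tx)-\beta(f))\,dt$. This function has nonpositive integral for every invariant measure on $\Lambda$, and $\mu_Y(F)=0$. By Sinai's lemma and the Ma\~n\'e lemma \cite{CoLoTh01} there is a H\"older function $\phi$ on $\Lambda$ such that
\begin{equation}\label{eq:mane}
\tilde F:=\phi\circ T-\phi-F\ge0,\qquad\tilde F|_Y=0.
\end{equation}
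Conversely, a function $G$ supported near $\Lambda$ in $\Sigma$ is obtained by integrating the function $\hat G(\varphi_tx):=G(x)\zeta(t)$ along orbits, where $\zeta$ is a fixed bump function of integral one supported at small positive times.

Let $p(n)$ be the number of words of length $n$ in $Y$. This function is strictly increasing, and Theorem \ref{th:uniform} gives
\begin{equation}\label{eq:linear}
p(n)\le Cn\quad\text{for infinitely many }n.
\end{equation}
In particular $p(n)=e^{o(n)}$. Let $\Lambda_k\subseteq\Lambda$ be the transitive subshift of finite type whose words of length $k$ are those of $Y$. Its entropy tends to zero as $k\to\infty$. The definition of the weights therefore shows that for every $\varepsilon>0$ there are $k$ and $c$ such that
\begin{equation}\label{eq:weight}
\varpi(\gamma)\ge ce^{-\varepsilon|\gamma|}\quad\text{for every closed orbit $\gamma$ passing through }\Lambda_k.
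\end{equation}

Let $\mathcal G_n$ be the strongly connected graph whose vertices and edges are the words of $Y$ of lengths $n$ and $n+1$. Let $q_n\le p(n)$ be the greatest common divisor of the lengths of its cycles. The cyclic classes of $\mathcal G_n$ define a \emph{phase} $\theta_n\colon Y\to\mathbb Z/q_n\mathbb Z$ with $\theta_n\circ T=\theta_n+1$. Two points which agree on an interval of length $n$ have the same phase.

\emph{We first claim} that there is $c_0>0$ such that for large $n$, each word $v$ of length at most $c_0n$ has frequency exactly $\mu_Y[v]$ in every cycle of $\mathcal G_n$. A cycle defines a periodic orbit within $C\lambda^{n/2}$ of $Y$. By \eqref{eq:mane} the corresponding closed orbit $\gamma$ has $\beta(f)-\nu_\gamma(f)\le Ce^{-cn}$. The indicator function of $[v]$ extends to a function $G$ with Lipschitz constant $O(b^{c_0n})$. Apply (T1) to $\hat G$ and to the corresponding lift of $1_\Lambda$. If $c_0$ is small, this shows that the frequency of $v$ is within $Ce^{-cn}$ of $\mu_Y[v]$.

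For simple cycles these frequencies are fractions with denominator at most $p(n)=e^{o(n)}$, so they are all equal. Every cycle decomposes into simple cycles, and the distribution of $\mu_Y$ on the edges is a convex combination of the uniform distributions on simple cycles. The claim follows.

Thus $\mu_Y[v]$ is a positive multiple of $1/q_n$ for each such word of $Y$, and so
\begin{equation}\label{eq:q}
c_0n\le p(\lfloor c_0n\rfloor)\le q_n\le p(n).
\end{equation}
In particular $Y$ has no periodic points. Also $q_j<q_n$ for $j:=\lfloor c_0n\rfloor-1$. If any two points agreeing on $[0,j)$ had the same phase $\theta_n$, then $q_n$ would divide $q_j$. Hence
\begin{equation}\label{eq:phase}
\theta_n(x)\ne\theta_n(y)\quad\text{for some }x,y\in Y\text{ which agree on }[0,\lfloor c_0n\rfloor-1).
\end{equation}

\emph{Our second claim} is that there are a constant $D$ and infinitely many $\ell$, which we call \emph{good scales}, with two properties. The first is that every word of length $\ell$ in $Y$ occurs in every word of length $D\ell$ in $Y$. The second is that there are at most $D$ pairs of words $(x_{(-\ell,\ell]},y_{(-\ell,\ell]})$ for which $x,y\in Y$ agree on $(-\ell,0]$ and $x_1\ne y_1$.

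Take $n$ as in \eqref{eq:linear}, and choose $\ell\in[c_0n/4,c_0n/2]$ with $p(\ell+1)-p(\ell)\le C$. A word of length $p(n)+n$ traverses a cycle of $\mathcal G_n$, so the first property follows from the first claim. At most $C$ words of length $\ell$ can be extended to the right in more than one way. Each has measure at most $1/q_\ell\le C/n$, while each of its extensions of length $2\ell$ has measure at least $1/q_n\ge c/n$. This proves the second property.

We now consider the effect of exchanging the futures of two orbits. Let $a,a'$ be two pasts $(a_t)_{t\le0}$ and $e,e'$ two futures $(e_t)_{t\ge0}$ in $\Lambda$, all having the same symbol at time $0$. They form a \emph{rectangle} $Q=(a,a';e,e')$ with corners $ae,ae',a'e,a'e'\in\Lambda$. Its \emph{window} $[t_-,t_+]$ is the largest interval containing $0$ on which the corners agree. Define
\begin{align*}
s_t&:=\max\{|T^t(ae)-T^t(a'e)|,\ |T^t(ae')-T^t(a'e')|\},\\
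u_t&:=\max\{|T^t(ae)-T^t(ae')|,\ |T^t(a'e)-T^t(a'e')|\},\\
\Delta_tG&:=G(T^t(ae))+G(T^t(a'e'))-G(T^t(ae'))-G(T^t(a'e)).
\end{align*}
Thus $s_t$ and $u_t$ measure the stable and unstable sides of the rectangle at time $t$. Opposite sides differ by the vector $w_t:=\Delta_t(\mathrm{id})$. Put
\[Q(G):=\sum_{t\in\mathbb Z}\Delta_tG,\qquad|Q|:=\sum_{t\in\mathbb Z}s_tu_t.\]
The stable sides contract at rate $\lambda$ after time $t_-$, at which they have length at least $c$. The symmetric statement holds for the unstable sides. If the window has length $n$ we therefore have
\begin{equation}\label{eq:area}
cb^{-n}\le|Q|\le Cn\lambda^n,\qquad\sum_{t\le t_-}u_t+\sum_{t\ge t_+}s_t\le C|Q|,
\end{equation}
while $|Q|=0$ if the window is infinite.

For $x,y\in Y$ with $x_0=y_0$, write $x^-,y^-$ for their pasts and $x^+,y^+$ for their futures, and let $Q_{x,y}:=(x^-,y^-;x^+,y^+)$. Rectangles annihilate coboundaries, so \eqref{eq:mane} gives
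\begin{equation}\label{eq:positive}
Q_{x,y}(F)=\sum_t\bigl(\tilde F(T^t(x^-y^+))+\tilde F(T^t(y^-x^+))\bigr)\ge0.
\end{equation}
Exchange inequalities of this kind are classical in Aubry--Mather theory, and were used for matrix products in \cite{BoRa16}.

\emph{Our third claim} is that every rectangle satisfies
\begin{equation}\label{eq:upper}
\sum_t|w_t|\le C|Q|,\qquad|Q(G)|\le C\|G\|_{C^2}|Q|.
\end{equation}
Since $|w_t|\le2\min(s_t,u_t)$, Taylor's theorem gives
\[\Delta_tG=DG(T^t(ae))w_t+O(\|G\|_{C^2}s_tu_t).\]
Taking $G=T$ we get $w_{t+1}=DT(T^t(ae))w_t+O(s_tu_t)$. The sequence $(w_t)$ is bounded, so hyperbolicity gives $|w_t|\le C\sum_j\lambda^{|t-j|}s_ju_j$. Both inequalities follow.

\emph{We can now dispose of the case $s\le2$, $f\in C^s(M)$}, using the period-halving device of \cite{HLMXZa}. For a periodic orbit $\gamma\subset\Lambda$ of least period $N$, define $m=m(\gamma)$ by $e^{-m}=\max_{x\in\gamma}\dist(x,Y)$. Let $\alpha$ be the upper limit of $m/N$ over all such orbits as $N\to\infty$. It is finite by \eqref{eq:q}, and positive by \eqref{eq:linear} applied to simple cycles. Take a sequence of orbits with $N\to\infty$ and $m/N\to\alpha$.

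Suppose that two points of $\gamma$ are at a small distance $\Delta>0$. Closing the shorter arc between them gives a periodic orbit of period at most $N/2$ within $C(\Delta+e^{-m})$ of $Y$. By the definition of $\alpha$ we get $\Delta\ge e^{-m/2-o(m)}$. An orbit which always stayed much closer to $\gamma$ than the least such $\Delta$ would follow $\gamma$ for ever and so be periodic. Hence some point of $Y$ is at distance at least $e^{-m/2-o(m)}$ from $\gamma$. So is a cylinder of length $O(m)$ about that point, and this cylinder has measure $e^{-o(m)}$ by the first claim. For a suitable $k=O(m)$ we thus have $\mu(\psi_{\gamma,k})\ge e^{-sm/2-o(m)}$. By (T2) and \eqref{eq:weight},
\begin{equation}\label{eq:low}
\beta(f)-\nu_\gamma(f)\ge e^{-sm/2-o(m)}.
\end{equation}

For an upper bound, consider a rectangle whose corners are within $\delta$ of each other at some time in its window, say time $0$. If $s=1$ then $|Q(F)|\le C\sum\min(s_t,u_t)\le C\delta$. For $t\ge0$ we have $s_tu_t\le C\lambda^t\delta(b^t\delta)^c$, where $c\in(0,1)$ is chosen with $\lambda b^c<1$, and symmetrically for $t\le0$. If $s=2$ it follows that $|Q(F)|\le C\delta^{1+c}$.

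Fix $x\in\gamma$ and choose $y^i\in Y$ such that $|T^iy^i-T^ix|\le e^{-m}$ and $i\mapsto T^iy^i$ has period $N$. Let $x^i$ agree with $x$ up to time $i$ and with $y^i$ from time $i$ onwards. Put $D_i:=\sum_t(\tilde F(T^tx^{i+1})-\tilde F(T^tx^i))$. Since $T^Nx^N=x^0$, the sum $D_0+\cdots+D_{N-1}$ equals the sum of $\tilde F$ over $\gamma$, which is $|\gamma|(\beta(f)-\nu_\gamma(f))$. Cutting at time $i$, let $Q$ be the rectangle with the pasts of $x,y^i$ and the futures of $y^{i+1},y^i$, and let $Q'$ be the rectangle of the pair $y^i,y^{i+1}$. Then $D_i-Q(\tilde F)$ is the sum of $\tilde F$ along the orbit with the past of $y^i$ and the future of $y^{i+1}$. By \eqref{eq:positive} we get $D_i\le|Q(F)|+Q'(F)$. Both rectangles have $\delta=O(e^{-m})$. Hence $\beta(f)-\nu_\gamma(f)$ is $O(e^{-m})$ if $s=1$ and $O(e^{-(1+c)m})$ if $s=2$, contradicting \eqref{eq:low}.

From now on $f\in C^2(M)$ and $s$ is arbitrary. \emph{Our fourth claim} is that for fixed $A$, as $\ell\to\infty$ through good scales,
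\begin{equation}\label{eq:twist}
Q_{x,y}(F)\ge e^{-o(\ell)}|Q_{x,y}|
\end{equation}
uniformly over $x,y\in Y$ whose window has length between $\ell$ and $A\ell$. Write $Q:=Q_{x,y}$, and let $\delta>0$ be small.

We begin by showing that $|Q|$ is essentially attained at an end of the window. Fix an Oseledets regular point $z\in Y$. Uniformly in $v\ne0$, the function $t\mapsto\log|DT^t(z)v|$ is within $o(\ell)$ of a convex function on $[0,D\ell]$, namely a maximum of affine functions. Let $t$ lie in the window at distance at least $\delta\ell$ from its ends. By the second claim there is $j\in[\delta\ell,D\ell-\delta\ell]$ such that all four corners at time $t$ are within $C\lambda^{\delta\ell}$ of $T^jz$. Put $h:=\lfloor\delta^2\ell\rfloor$. If $\delta$ is small then $T^{\pm h}$ changes the length of each side in the same way as $DT^{\pm h}(T^jz)$ does, up to a factor of two. Hence
\[(s_tu_t)^2\le e^{o(\ell)}(s_{t-h}u_{t-h})(s_{t+h}u_{t+h}).\]
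The window contains boundedly many steps of length $h$. On such a progression the maximum of $s_tu_t$ is therefore attained, up to a factor $e^{o(\ell)}$, within $2\delta\ell$ of an end of the window. It follows that $|Q|\le e^{C\delta\ell}\max(u_{t_-},s_{t_+})$ for large $\ell$. As $\delta$ is arbitrary and the two cases are symmetric, we may assume that $u_{t_-}\ge e^{-o(\ell)}|Q|$.

We next construct a smooth function which detects $Q$. Let $t_*:=t_-+\lfloor\delta\ell\rfloor$, $x_*:=T^{t_*}x$ and $\varrho:=b^{-2\delta\ell}$. For large $\ell$ we have $u_{t_*}\ge e^{c\delta\ell}|Q|$ and $|T^{t_*}y-x_*|>4\varrho$. There are $O(\ell)$ corners at times in the window. We can thus choose a ball $O$ about $x_*$, of radius between $\varrho$ and $2\varrho$, whose boundary is at distance at least $\varrho/\ell^2$ from all of them.

At each time the smaller of $s_t$ and $u_t$ is at most $|Q|^{1/2}<\varrho/\ell^2$. Call the corresponding two sides \emph{short}. At a time in the window each short side lies wholly inside or wholly outside $O$. Consider the signed sum
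\[\Xi:=\sum_{t_-\le t\le t_+}\Delta_t\bigl(1_O\cdot(\mathrm{id}-x_*)\bigr).\]
A time at which both short sides lie in $O$ contributes $w_t$. Call a time \emph{split} if exactly one of them does. A split time contributes that side, up to sign. The time $t_*$ is split, and its short sides are unstable.

At a split time $t$, one of $T^tx$ and $T^ty$ lies in $O$. Points of $O\cap Y$ agree on an interval of some length $j\in[c\delta\ell,\ell]$, and $\theta_j(x)=\theta_j(y)$. The difference of two split times is therefore a multiple of $q_j\ge c\delta\ell$. Consequently, among split times with short unstable sides the last value of $u_t$ is exponentially larger than the sum of the others. The same is true of the first value of $s_t$ among split times with short stable sides. The one or two dominant vectors are nearly tangent to the unstable and stable spaces at $x_*$ respectively, so they cannot cancel. By \eqref{eq:upper}, each side has the length $s_t$ or $u_t$ up to an error $O(|Q|)$, and the terms $w_t$ contribute $O(|Q|)$ in total. We conclude that $|\Xi|\ge cu_{t_*}$.

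Let $G$ be the product of $\langle\Xi/|\Xi|,\,\cdot-x_*\rangle$ with a smoothing of $1_O$ at scale $\varrho/\ell^2$. Then $|G|_\infty\le C\varrho$, $\Lip G\le C\ell^2$ and $\|G\|_{C^{s'}}\le e^{C\delta\ell}$. By \eqref{eq:area} the times outside the window contribute $O(\ell^2|Q|)$ to $Q(G)$, and by \eqref{eq:upper} we have $|Q(R)|\le C|Q|$. Hence, for large $\ell$,
\begin{equation}\label{eq:detect}
Q(G)-\mu(\hat G)Q(R)\ge e^{c\delta\ell}|Q|.
\end{equation}

It remains to approximate $Q$ by closed orbits. Fix $\varepsilon>0$ and take $k$ from \eqref{eq:weight}. Truncate the two pasts and the two futures at length $J:=A'\ell$, where $A'$ is a large constant. Continue each future to each past within $\Lambda_k$ through one fixed word of length $J$, using for each of the four ends one connecting word of bounded length. This gives four periodic orbits in $\Lambda_k$ of period $O(\ell)$.

The alternating sum of a Lipschitz function over these orbits differs from its value under $Q$ by $O(J\lambda^{J/2})$ times its Lipschitz constant. Indeed, for $|t|\le J/2$ the orbits are within $C\lambda^{J/2}$ of the corners, and at all other times they cancel in pairs to the same accuracy. If $A'$ is large then the errors for $F$, $G$ and $R$ are at most $e^{-\ell}|Q|$, by \eqref{eq:area}. Apply \eqref{eq:T2} to the resulting $L\in\mathcal L$ and to $\hat G$. Using \eqref{eq:weight} and \eqref{eq:detect} we obtain
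\[|Q(F)|+e^{-\ell}|Q|\ge ce^{-CA'\varepsilon\ell}\bigl(e^{-C\delta\ell}|Q|\bigr)^{1+\varepsilon}.\]
Now $|Q|\ge cb^{-A\ell}$, the numbers $\delta$ and $\varepsilon$ are arbitrary, and $Q(F)\ge0$ by \eqref{eq:positive}. This proves \eqref{eq:twist}.

Only now do we use the hypothesis on the exponents. As $Y$ is infinite, neither of its invariant bundles is trivial. Reversing time if necessary, we may assume that the unstable bundle is one-dimensional. \emph{Our fifth claim} is that
\begin{equation}\label{eq:triangle}
|(a,a'';e,e')|\le C|(a,a';e,e')|+C|(a',a'';e,e')|,
\end{equation}
and that if $e''$ agrees with $e$ for $j\ge0$ steps longer than $e'$ does, then
\begin{equation}\label{eq:compare}
|(a,a';e,e'')|\le C(1+j)\lambda^j|(a,a';e,e')|.
\end{equation}
In \eqref{eq:triangle} the stable sides satisfy the triangle inequality. The unstable sides with pasts $a$ and $a''$ differ from that with past $a'$ by the vectors $w_t$ of the two rectangles on the right. Thus \eqref{eq:triangle} follows from \eqref{eq:upper}.

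For \eqref{eq:compare} put $s_t':=|T^t(ae)-T^t(a'e)|$. We show first that $Q:=(a,a';e,e')$ satisfies $|Q|\le CZ$, where $Z:=\sum_{t\le t_+}s'_tu_t$. Fix a large $k$. If the window has length at most $2k$ then $Z$ is bounded below and there is nothing to prove. Otherwise, since $s_t\le s'_t+|w_t|$, \eqref{eq:upper} gives
\[\sum_{t\le t_+-k}s_tu_t\le Z+C\lambda^k|Q|,\qquad\sum_{t>t_+-k}s_tu_t\le C\lambda^ks_{t_+-2k}\le Cb^{2k}Z+C\lambda^k|Q|,\]
and the bound follows.

We apply this bound to $(a,a';e,e'')$, which has the same $s_t'$, and write $u_t''$ for its unstable sides. We have $u''_{t_+}\le C\lambda^j$, while both unstable sides of $Q$ have length at least $c$ at time $t_+$. Bounded distortion along unstable curves gives $u''_t\le C\lambda^ju_t$ for all $t\le t_+$. Each of the $j$ remaining terms $s'_tu''_t$ is at most $C\lambda^js'_{t_+}\le C\lambda^j|Q|$. This proves \eqref{eq:compare}.

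We may now complete the proof. Let $\eta_n$ be the infimum of $|Q_{x,y}|$ over all $x,y\in Y$ with $x_0=y_0$ and $\theta_n(x)\ne\theta_n(y)$. The window of such a pair has length less than $n$, so \eqref{eq:phase} and \eqref{eq:area} give $cb^{-n}\le\eta_n\le Ce^{-cn}$.

Let $\ell$ be a large good scale and $A_0$ a large constant. For each of $n=A_0\ell,A_0^2\ell,\ldots,A_0^{D+1}\ell$ choose such a pair with $|Q_{x,y}|\le2\eta_n$, shifted so that its window ends at $0$. By \eqref{eq:area} these windows have length at least $\ell$. By the second claim two of the pairs, say $(x,y)$ and $(\bar x,\bar y)$, have the same words on $(-\ell,\ell]$. Let $(x,y)$ be the one with the smaller index $n$, and put $\eta:=\eta_n$. Then
\begin{equation}\label{eq:pairs}
\theta_n(x)\ne\theta_n(y),\qquad|Q_{x,y}|\le2\eta,\qquad|Q_{\bar x,\bar y}|<\eta.
\end{equation}

Let $I$ be the maximum of $|(a,a';x^+,y^+)|$ over $a,a'\in\{x^-,y^-,\bar x^-,\bar y^-\}$. By \eqref{eq:compare}, replacing $x^+$ with $\bar x^+$ or $y^+$ with $\bar y^+$ changes these quantities by a bounded factor. By the same inequality, every rectangle with two of these pasts and with futures $x^+,\bar x^+$ or $y^+,\bar y^+$ has size at most $C\ell\lambda^\ell I$. Call such rectangles \emph{thin}. By \eqref{eq:triangle} and \eqref{eq:pairs},
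\begin{equation}\label{eq:I}
I\le C\eta+C|Q_{x,\bar y}|.
\end{equation}
As functionals, rectangles are additive in each pair of arguments. In particular
\[(x^-,\bar y^-;x^+,y^+)+(\bar x^-,y^-;x^+,y^+)=(x^-,y^-;x^+,y^+)+(\bar x^-,\bar y^-;x^+,y^+),\]
and the two terms on the left differ from $Q_{x,\bar y}$ and $Q_{\bar x,y}$ by thin rectangles. From \eqref{eq:positive} and \eqref{eq:upper} we deduce that
\[Q_{x,\bar y}(F)\le Q_{x,\bar y}(F)+Q_{\bar x,y}(F)\le C\eta+C\ell\lambda^\ell I.\]
If $|Q_{x,\bar y}|\ge\eta$ then the window of $Q_{x,\bar y}$ has length $O(\ell)$ by \eqref{eq:area}, and \eqref{eq:twist} applies. In either case $|Q_{x,\bar y}|\le e^{o(\ell)}(\eta+\lambda^\ell I)$. Together with \eqref{eq:I} this gives $I\le e^{o(\ell)}\eta$.

The rectangles $Q_{x,\bar x}$ and $Q_{y,\bar y}$ are thin, so for large $\ell$ their sizes are less than $\eta$. The same is true of $Q_{\bar x,\bar y}$. By the definition of $\eta$,
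\[\theta_n(x)=\theta_n(\bar x)=\theta_n(\bar y)=\theta_n(y),\]
which contradicts \eqref{eq:pairs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Consider first a flow. Let $\mathcal O$ be the open set of $f\in C^1(M)$ having a neighbourhood on which one periodic measure is the unique maximising measure. We define countably many subsets $\mathcal B$ of $C^1(M)$. For each $k$ we take the set of functions with two maximising measures at distance at least $1/k$, in a fixed metric for the weak-* topology. For each Pesin set $P$ we take the set of functions outside $\mathcal O$ having a maximising measure with $\mu(P)\ge\frac12$. If $r\ge3$ we use only those $P$ with $\min(\dim E^s,\dim E^u)\le1$.

Each $\mathcal B$ is closed and invariant under multiplication by positive numbers. A function which lies in none of them has a unique, hence ergodic, maximising measure satisfying (i), (ii) or (iii). Closed shy sets are nowhere dense, so it suffices to show that each $\mathcal B$ is shy in $C^r(M)$.

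Let $m_s$ be the law of the random sum in Proposition \ref{pr:typical}. It has compact support in $C^s(M)$. If $r$ is finite then by Theorem \ref{th:periodic} and (T3) no $r$-typical function of class $C^r$ belongs to $\mathcal B$. Thus $m_r$ vanishes on every translate of $\mathcal B\cap C^r(M)$.

Let $r=\infty$. The same argument gives $m_s(\mathcal B-f)=0$ for all $s$ and all $f\in C^2(M)$. This remains true after rescaling the sum so that all its partial sums have $C^s$ norm at most $2^{-s}$. Let $m_{s,J}$ be the law of the $J$th rescaled partial sum, which has compact support in $C^\infty(M)$. The ball $\{\|f\|_{C^3}\le s\}$ is relatively compact in $C^2(M)$ and $\mathcal B$ is closed. By Fatou's lemma, $m_{s,J}(\mathcal B-f)$ therefore tends to zero uniformly on this ball as $J\to\infty$. Choose $J(s)$ for which it is at most $1/s$.

The infinite convolution $m$ of the measures $m_{s,J(s)}$, $s\ge3$, has compact support in $C^\infty(M)$. If $f\in C^\infty(M)$ and $s\ge\|f\|_{C^3}+3$, then conditioning on all the other factors gives $m(\mathcal B-f)\le1/s$. Hence $m(\mathcal B-f)=0$, and the theorem is proved for flows.

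Given a diffeomorphism, let $\hat M$ be its suspension with roof function $1$. Integration along the fibres is a continuous linear map $C^r(\hat M)\to C^r(M)$ with a continuous linear right inverse. Maximising measures, periodicity and nonzero exponents correspond under this map. Each set $\mathcal B$ is therefore the preimage of a closed subset of $C^r(M)$, and the image of the measure constructed above vanishes on all translates of that subset.
\end{proof}

We end by comparing the argument with that of \cite{Mo21} and indicating what remains open. Uniqueness was obtained there from the almost everywhere differentiability of $\beta$ along lines. Proposition \ref{pr:typical} uses the same convex functions, but estimates their second differences and the measure of their sublevel sets. This is our only use of randomness in $f$.

Theorem \ref{th:uniform} and the first four claims in the proof of Theorem \ref{th:periodic} hold in every dimension. For finite $r$ and prevalent $f$, a non-periodic hyperbolic maximising measure would thus have to be carried by a uniformly hyperbolic subshift of zero entropy satisfying \eqref{eq:linear} and \eqref{eq:q}. The restriction on the exponents enters only through \eqref{eq:compare}. When the unstable bundle has higher dimension, two futures may separate along a strong direction while a third separates later along a weak one, and this inequality can fail. We leave open the question of whether alternative (iii) can nevertheless be removed from Theorem \ref{th:main}.

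\end{document}
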